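\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\up}{up}
\newcommand{\one}{\mathbf 1}
\newcommand{\G}{\mathcal G}
\newcommand{\D}{\mathcal D}
\newcommand{\T}{\mathcal T}
\newcommand{\NP}{\mathcal{NP}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{example}{Example}
\newtheorem{observation}{Observation}

\title{Submodular minimization over a box: cubics in polynomial time and quadratics in strongly polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the global minimization of a submodular polynomial over the unit hypercube, with no assumption of convexity or sparsity. For cubic objectives, we compute an $\epsilon$-optimal solution in time polynomial in the input size and $\log(1/\epsilon)$. The known general algorithms are polynomial in $1/\epsilon$. For quadratic objectives, we compute an exact minimizer in strongly polynomial time, even in the presence of nonconvex and discontinuous separable piecewise quadratic terms. Both algorithms condition on discrete variables, chosen so that the negative curvature of the remaining continuous problem is controlled by its optimality gap. We also show that the sign assumption is sharp: a single bilinear term with a positive coefficient makes the quadratic problem $\NP$-hard.
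\end{abstract}

\emph{Key words:} nonconvex quadratic programming, cubic optimization, continuous submodular minimization, strongly polynomial algorithm.

\section{Introduction}

Let $f$ be a polynomial with rational coefficients. Our subject is the problem
\begin{equation}\label{P}\tag{P}
f^*:=\min\big\{f(x):\ x\in[0,1]^n\big\}
\end{equation}
when $f$ is \emph{submodular}, that is,
\[
f(x\wedge y)+f(x\vee y)\le f(x)+f(y),\qquad\forall x,y\in[0,1]^n.
\]
Here $\wedge$ and $\vee$ are the componentwise minimum and maximum. Equivalently, $\partial_i\partial_jf\le0$ on $[0,1]^n$ for all $i\ne j$. Nothing is assumed about $\partial_i^2f$, so $f$ may have exponentially many local minimizers. In degree two, Problem~\eqref{P} reads
\begin{equation}\label{QP}\tag{QP}
\min\big\{x^\top Qx+c^\top x:\ x\in[0,1]^n\big\},\qquad Q=Q^\top,\quad Q_{ij}\le0\ \ \forall i\neq j .
\end{equation}
It contains the minimum cut problem, and it models the pricing of substitute products~\cite{BNW}.

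We write $\gap(x):=f(x)-f^*$. An algorithm is \emph{strongly polynomial} if its number of arithmetic operations and comparisons is polynomial in the number of input entries, and all the numbers it produces have size polynomial in the input size.

\subsection{Convex relaxations}

Kim and Kojima~\cite{KK} proved that semidefinite and second-order cone relaxations of Problem~\eqref{QP} are exact when $c\le0$. For general $c$, Burer, Natarajan and Willemsen~\cite{BNW} showed that a semidefinite relaxation with McCormick inequalities is exact for $n\le3$ but not for $n=4$. Their revision of September 2026 lists the complexity of Problem~\eqref{QP} as open. Zhang and Wang~\cite{ZW} showed that the relaxation gap can grow linearly with $n$.

Dey and Khajavirad~\cite{DK} studied box-constrained quadratic programs with arbitrary signs. The variables with $Q_{ii}\le0$ can be taken binary. If no two of the other variables interact, then the problem left by each binary assignment is convex. Summing the perspectives of these conditional problems, they obtained second-order cone descriptions of the convex hull, which have polynomial size under sparsity assumptions. Further tractable classes, and the role of treewidth, are studied in~\cite{Kha,DPK}.

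\subsection{Discretization and submodular function minimization}

If the diagonal of $Q$ is nonpositive, then Problem~\eqref{QP} has a binary minimizer and reduces to minimum cut~\cite{PR}. More generally, submodular set functions can be minimized in strongly polynomial time~\cite{GLS,IFF,Sch}. G\'omez and Han~\cite{GH} used this to solve submodular problems with indicator variables, provided that the objective is convex in the continuous variables.

Without convexity, the standard approach replaces $[0,1]$ by a uniform grid and encodes each variable by binary thresholds~\cite{Ish,Bach,ALS}. It finds a point with gap at most $\epsilon$ in time polynomial in $n$ and $\Lambda/\epsilon$, where $\Lambda$ is a Lipschitz constant of $f$. This is exponential in the number of digits of accuracy. To our knowledge, it is the best published guarantee that covers all submodular quadratics, or all submodular cubics.

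\subsection{Our contributions}

We start from the principle behind~\cite{DK}: let discrete variables carry the nonconvexity, and solve a convex problem for each of their assignments. In our setting there may be no variable that can be taken binary, so we create the discrete variables ourselves. They record the order of magnitude of the distance from each $x_i$ to its bounds. Submodularity then takes the place of sparsity in avoiding an enumeration of the assignments. We obtain the following results.

\begin{enumerate}
\item In Section~\ref{sec:scheme}, we partition the domain into cells on which the negative curvature of $f$ at each point $x$ is a small fraction of $\gap(x)$. This holds for all polynomials of degree at most three.

\item In Section~\ref{sec:cubic}, we solve Problem~\eqref{P} for every submodular cubic to accuracy $\epsilon$, in time polynomial in the input size and $\log(1/\epsilon)$ (Theorem~\ref{th:cubic}).

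\item In Section~\ref{sec:strong}, we solve Problem~\eqref{QP} exactly in strongly polynomial time (Theorem~\ref{th:strong}). This is stronger than the polynomial solvability asked about in~\cite{BNW}. The main difficulty is that the number of possible orders of magnitude grows with the size of the coefficients. We show how to locate the polynomially many that matter at each stage.

\item In Section~\ref{sec:ext}, we extend Theorem~\ref{th:strong} to separable piecewise quadratic terms. We also prove that the problem becomes $\NP$-hard if one pair $Q_{ij}=Q_{ji}$ may be positive (Theorem~\ref{th:hard}).
\end{enumerate}

Section~\ref{sec:prelim} collects the tools used in these proofs.

\section{Preliminaries}\label{sec:prelim}

This section has two parts: submodular functions on finite grids, and a monotone pivoting method for Problem~\eqref{QP}.

\subsection{Submodular functions on grids}

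If $g$ is submodular and nonnegative on a lattice, then
\begin{equation}\label{subadd}
g(x\wedge y)\le g(x)+g(y),\qquad g(x\vee y)\le g(x)+g(y).
\end{equation}
In particular, this applies to $g=\gap$.

A \emph{grid} is a lattice $\G=[N_1]\times\dots\times[N_n]$, and we put $N:=\sum_kN_k$. A \emph{quadrant} is a set $\{a\in\G: a_k\ge s,\ a_l\le t\}$ with $s\in[N_k]$ and $t\in[N_l]$, where $k=l$ is allowed. There are at most $N^2$ quadrants. A quadrant and its complement are both closed under $\wedge$ and $\vee$. A \emph{described sublattice} is a nonempty set $\D\subseteq\G$ given by a list of quadrants whose union is $\G\setminus\D$.

Identify $a\in\G$ with the set of thresholds $\{(k,s):s\le a_k\}$. Deleting a quadrant either forbids a threshold or imposes an implication between two thresholds. Hence the least and the greatest element of $\D$ satisfying given coordinate bounds can be found by graph search. The algorithm of~\cite{Iwa}, with the reduction for ring families in~\cite{Sch}, therefore gives the following.

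\begin{proposition}[\cite{Sch,Iwa}]\label{sfm}
A submodular function on a described sublattice $\D$, given by a value oracle, can be minimized over $\D$, or over the intersection of $\D$ with a quadrant, using a number of oracle calls and arithmetic operations polynomial in $N$. All the numbers have size polynomial in $N$ and in the size of the function values.
\end{proposition}

The next lemma shrinks $\D$ using only an approximation of the objective. Making progress by discovering implications is an idea of Iwata, Fleischer and Fujishige~\cite{IFF}.

\begin{lemma}\label{prune}
Let $\varphi$ and $\varphi'$ be submodular on a described sublattice $\D$, with $|\varphi-\varphi'|\le e$ on $\D$ for a given number $e$. Using at most $N^2+1$ minimizations of $\varphi'$, one can compute a described sublattice $\D'\subseteq\D$ that contains every minimizer of $\varphi$ over $\D$ and satisfies
\[
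\max_{\D'}\varphi\le\min_{\D}\varphi+4n^2e .
\]
\end{lemma}

\begin{proof}
Let $m:=\min_\D\varphi'$. Obtain $\D'$ by deleting every quadrant $U$ that meets $\D$ and has $\min_{\D\cap U}\varphi'>m+2e$. A minimizer $a$ of $\varphi$ has $\varphi'(a)\le\min_\D\varphi+e\le m+2e$, so it is not deleted.

Let $a\in\D'$ and $k,l\in[n]$. The quadrant $\{b:b_k\ge a_k,\ b_l\le a_l\}$ contains $a$, so it was not deleted. It therefore contains some $b^{kl}\in\D$ with $\varphi(b^{kl})\le m+3e\le\min_\D\varphi+4e$. The point $\bigwedge_lb^{kl}$ is at most $a$ and agrees with $a$ in coordinate $k$. Thus $a=\bigvee_k\bigwedge_lb^{kl}$. Now apply~\eqref{subadd} to $\varphi-\min_\D\varphi$ on $\D$.
\end{proof}

The \emph{range} of a function on a set is its maximum minus its minimum. It can be estimated from few evaluations.

\begin{lemma}\label{test}
Given a described sublattice $\D$, one can compute in time polynomial in $N$ a set $\T\subseteq\D$ such that the range of any submodular $\varphi$ on $\D$ is at most $3N$ times its range on $\T$.
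\end{lemma}

\begin{proof}
Let $\bot$ and $\top$ be the least and greatest elements of $\D$. For each $(k,s)$ with $\bot_k<s\le\top_k$, let $b$ be the least element of $\D$ with $b_k\ge s$, and let $b^\circ$ be the greatest element of $\D$ with $b^\circ\le b$ and $b^\circ_k<s$. Let $\T$ consist of $\bot$, $\top$ and all these $b,b^\circ$. Denote by $\rho$ the range of $\varphi$ on $\T$.

Suppose that $a'$ covers $a$ in $\D$. Choose $k$ with $a_k<a'_k$, and take $b,b^\circ$ for $s=a_k+1$. Then $a\vee b=a'$ and $a\wedge b\le b^\circ$. The element $a\vee b^\circ$ lies between $a$ and $a'$ and differs from $a'$, so it equals $a$. Hence $a\wedge b=b^\circ$, and
\[
\varphi(a')-\varphi(a)\le\varphi(b)-\varphi(b^\circ)\le\rho .
\]
A chain in $\D$ has at most $N$ steps. Thus $\varphi(\top)-N\rho\le\varphi(a)\le\varphi(\bot)+N\rho$ for all $a\in\D$, and the range on $\D$ is at most $(2N+1)\rho$.
\end{proof}

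\subsection{Supersolutions of quadratic programs}

In this subsection $f$ is a submodular quadratic with Hessian $2Q$. We call $w\in[0,1]^n$ a \emph{supersolution} if $\partial_kf(w)\ge0$ whenever $w_k<1$. Every minimizer is a supersolution. We write $A(w):=\{k:w_k=1\}$.

The next lemma is a variant of Chandrasekaran's algorithm~\cite{Cha} and of the least element theory of $Z$-matrices~\cite{CPS}. We prove it because we need the whole path, and because $Q$ may be indefinite.

\begin{lemma}\label{ascent}
For every $p^0\in[0,1]^n$ there is a least supersolution above $p^0$, denoted by $\up(p^0)$. One can compute in strongly polynomial time a polygonal path $p^0\le p^1\le\dots\le p^r=\up(p^0)$, with $r\le2n$, such that:
\begin{itemize}
\item[(i)] along each segment, $\partial_mf\le0$ for every coordinate $m$ that moves on that segment;
\item[(ii)] $\partial_mf(p^r)\le0$ whenever $p^r_m>p^0_m$.
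\end{itemize}
In particular, $\up(0)$ is a KKT point.
\end{lemma}

\begin{proof}
We maintain a point $x$ and a set $F$ such that $Q_{FF}$ is positive definite, and $x_m<1$ and $\partial_mf(x)=0$ for $m\in F$. Initially $x=p^0$ and $F=\emptyset$. While $x$ is not a supersolution, choose $k$ with $x_k<1$ and $\partial_kf(x)<0$, keeping the previous $k$ if it still qualifies. Put
\[
d_k=1,\qquad d_F=-Q_{FF}^{-1}Q_{Fk},\qquad d_m=0\ \text{ otherwise}.
\]
A positive definite matrix with nonpositive off-diagonal entries has a nonnegative inverse~\cite{CPS}, so $d\ge0$. Moreover $(Qd)_F=0$.

Move along $d$ until a moving coordinate reaches $1$ or $\partial_kf$ reaches $0$. In the latter case the Schur complement $(Qd)_k$ is positive, so we can add $k$ to $F$, and we do so. Then remove from $F$ the coordinates equal to $1$. Each index enters $F$ at most once and reaches $1$ at most once, so there are at most $2n$ steps. Property~(i) holds by construction. Property~(ii) follows because $\partial_mf$ cannot increase on a segment where $x_m$ is constant.

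The end of each step is the unique solution of a linear system. It consists of the equations $\partial_mf=0$ for $m\in F$, an equation $x_m=p^0_m$ or $x_m=1$ for each $m\notin F\cup\{k\}$, and an equation that ended the step. Hence all the numbers have polynomial size.

It remains to show that the path stays below every supersolution $w\ge p^0$. If not, let $\bar x$ be its last point with $\bar x\le w$, and consider the step leaving $\bar x$. Then $\partial_kf(\bar x)<0$, and $S:=\{m:d_m>0,\ \bar x_m=w_m\}$ is nonempty. For $m\in S$ we have $w_m<1$, so
\[
0\le\partial_mf(w)=\partial_mf(\bar x)+2\sum_{l\ne m}Q_{ml}(w_l-\bar x_l).
\]
All the terms on the right are nonpositive, so they vanish. Thus $k\notin S$, and $Q_{ml}=0$ whenever $m\in S$, $l\notin S$ and $d_l>0$. This gives $S\subseteq F$ and $Q_{SS}d_S=(Qd)_S=0$, which contradicts positive definiteness.
\end{proof}

Let $p\le q$ and $u:=q-p$, and let $u\circ\tau$ denote the entrywise product with $\tau\in\mathbb R^n$. Expanding $f$ at $p$ and using $2Qu=\nabla f(q)-\nabla f(p)$ gives
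\begin{equation}\label{identity}
f(p+u\circ\tau)-f(p)=\sum_{k<l}|Q_{kl}|u_ku_l(\tau_k-\tau_l)^2+\sum_ku_k\Big[\Big(\tau_k-\frac{\tau_k^2}2\Big)\partial_kf(p)+\frac{\tau_k^2}2\,\partial_kf(q)\Big].
\end{equation}
This is a form of the classical ground state representation of a $Z$-matrix.

\begin{lemma}\label{barrier}
Let $y\le w$ be supersolutions with $A(y)=A(w)$. Then $f(z)\ge f(y)$ whenever $y\le z\le2w-y$.
\end{lemma}

\begin{proof}
Apply~\eqref{identity} with $p=y$, $q=w$ and $\tau\in[0,2]^n$. If $u_k>0$, then $k\notin A(y)=A(w)$, so both partial derivatives are nonnegative. Hence every term is nonnegative.
\end{proof}

\section{Convexification by conditioning}\label{sec:scheme}

We now define the discrete variables on which we condition. In this section $f$ is submodular of degree at most three.

An interval $[l,r]\subseteq[0,1]$ is \emph{short} if $r-l\le\frac12\min\{l,1-r\}$. Single points are short, and so are subintervals of short intervals. A \emph{short product} is a set $X=X_1\times\dots\times X_n$ in which each $X_k$ is given as the union of a nonempty list of short intervals, each ending no later than the next one begins.

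\begin{observation}\label{split}
Let $0<l\le r<1$ and $0<\eta\le\frac12$ satisfy $l\ge\eta r$ and $1-r\ge\eta(1-l)$. Then $[l,r]$ can be cut into $O(\log(1/\eta))$ short intervals. It suffices to cut at $\frac12$, at the points $(\frac32)^il$ below $\frac12$, and at the points $1-(\frac32)^i(1-r)$ above $\frac12$, whenever these lie in $[l,r]$.
\end{observation}

Fix a short product $X$ and an integer $R\ge1$. Cut each interval of positive length into $R$ equal parts, and let $I_{k,1},\dots,I_{k,N_k}$ be the resulting list for $X_k$. Each element $a$ of the corresponding grid $\G$ defines a \emph{cell} $C(a):=\prod_kI_{k,a_k}$. Let $W_a$ be the diagonal matrix of its side lengths.

On each $I_{k,s}=[l,r]$ of positive length put $\psi_k(t):=(t-l)(t-r)/(r-l)^2$, and on single points put $\psi_k:=0$. This defines a function $\psi_k:X_k\to[-\frac14,0]$. For $\lambda\ge0$ let
\[
f_\lambda(x):=f(x)+\lambda\sum_k\psi_k(x_k),\qquad\varphi_\lambda(a):=\min_{C(a)}f_\lambda,\qquad\varphi:=\varphi_0 .
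\]
On each cell, $f_\lambda$ is an underestimator of the kind used in the $\alpha$BB method~\cite{AMF}. We write $\gap(a):=\varphi(a)-f^*$. The value $f^*$ always refers to the whole cube, and it may be smaller than $\min_Xf$.

The \emph{cell coordinates} of $C(a)$ are obtained by mapping each side of positive length increasingly and affinely onto $[0,1]$, and dropping the other variables. In these coordinates, the Hessian of $f_\lambda$ is the corresponding principal submatrix of
\begin{equation}\label{hess}
W_a\nabla^2f(x)W_a+2\lambda I .
\end{equation}

\begin{proposition}\label{cells}
The following hold.
\begin{itemize}
\item[(i)] For every $\lambda\ge0$, the function $\varphi_\lambda$ is submodular on $\G$, and $\varphi-n\lambda/4\le\varphi_\lambda\le\varphi$.
\item[(ii)] For every $a\in\G$ and $x\in C(a)$, we have $W_a\nabla^2f(x)W_a\succeq-\dfrac{2\gap(x)}{R^2}\,I$.
\end{itemize}
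\end{proposition}

\begin{proof}
Part~(i) is an instance of Topkis' theorem on partial minimization~\cite{Top}. If $x\in C(a)$ and $y\in C(b)$, then $x\wedge y\in C(a\wedge b)$ and $x\vee y\in C(a\vee b)$. The function $f_\lambda$ is submodular on $X$, since it differs from $f$ by a separable function. Taking $x$ and $y$ to be minimizers in their cells shows that $\varphi_\lambda$ is submodular. The bounds follow from $-\frac14\le\psi_k\le0$.

For part~(ii), let $v$ be a unit vector and put $h:=RW_av$. The original intervals are short, so $|h_k|\le\min\{x_k,1-x_k\}$ and $x\pm h\in[0,1]^n$. The terms of odd degree cancel in a second difference, and therefore
\[
h^\top\nabla^2f(x)h=f(x+h)+f(x-h)-2f(x)\ge-2\gap(x).\qedhere
\]
\end{proof}

\begin{example}
Let $f(x)=x_1(1-x_2)$, so that $f^*=0$. On a cell with side lengths $w_1,w_2$, the scaled Hessian has eigenvalues $\pm w_1w_2$. A uniform grid has the cell $[0,h]\times[1-h,1]$, which has negative curvature although its gap is zero. In a short product we have $w_1\le x_1/(2R)$ and $w_2\le(1-x_2)/(2R)$, so $w_1w_2\le\gap(x)/(4R^2)$ throughout the cell. $\diamond$
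\end{example}

When the conditional problems are convex, one can sum their perspectives as in~\cite{DK} to obtain a convex program with one term for each cell. That program has exponential size. Propositions~\ref{sfm} and~\ref{cells} allow us to find its optimal value while examining only polynomially many cells.

\section{Cubic objectives}\label{sec:cubic}

For a cubic $f$, Proposition~\ref{cells} need not make $f_\lambda$ convex on an entire cell, because a cell with a small gap can contain points with a large gap. It does place the minimizer in the region where the Hessian is positive semidefinite. For a cubic this region is convex, a fact that Ahmadi and Zhang~\cite{AZ} used to find local minimizers.

\begin{lemma}\label{ellipsoid}
Let $g$ be a rational polynomial of degree at most three, and let $\lambda,\eta>0$ be rational. Suppose that some minimizer $v^\circ$ of $g$ over $[0,1]^n$ satisfies $\nabla^2g(v^\circ)\succeq\lambda I$. Then a rational $v\in[0,1]^n$ with $g(v)\le g(v^\circ)+\eta$ can be computed deterministically, in time polynomial in the sizes of $g,\lambda,\eta$.
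\end{lemma}

\begin{proof}
The Hessian is affine, so $\Omega:=\{v\in[0,1]^n:\nabla^2g(v)\succeq0\}$ is convex and $g$ is convex on $\Omega$. Thus $K_t:=\{v\in\Omega:g(v)\le t\}$ is compact and convex. For rational $t$ and $\bar v$, we can in polynomial time either confirm that $\bar v\in K_t$, or find a violated linear inequality in $v$ that is valid for $K_t$:
\begin{itemize}
\item if $\bar v\notin[0,1]^n$, we use a bound;
\item if $\nabla^2g(\bar v)\not\succeq0$, Gaussian elimination gives $h$ with $h^\top\nabla^2g(\bar v)h<0$, and we use $h^\top\nabla^2g(v)h\ge0$;
\item if $\bar v\in\Omega$ and $g(\bar v)>t$, we use $g(\bar v)+\nabla g(\bar v)^\top(v-\bar v)\le t$.
\end{itemize}
Given such an oracle and $\nu>0$, the ellipsoid method finds a point of $K_t$ or certifies that its volume is less than $\nu$, in time polynomial in the data and $\log(1/\nu)$~\cite[Section~3.2]{GLS}.

Compute from the coefficients a number $\Lambda\ge1$ of polynomial size that bounds $|g|$ and the Lipschitz constants of $g$ and $\nabla^2g$ on the cube. We use the maximum norm for vectors and the spectral norm for matrices. Put $\omega:=\min\{\frac12,\frac\lambda\Lambda,\frac\eta{2\Lambda}\}$. If $t\ge g(v^\circ)+\eta/2$, then $K_t$ contains a cube of side $\omega$ with a vertex at $v^\circ$. With $\nu=\omega^n$, the method therefore either returns a point of value at most $t$, or proves that $t<g(v^\circ)+\eta/2$. Bisection on $t\in[-\Lambda,\Lambda]$ down to length $\eta/2$ completes the proof.
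\end{proof}

\begin{theorem}\label{th:cubic}
Let $f$ be a rational polynomial of degree at most three that is submodular on $[0,1]^n$, and let $\epsilon\in(0,1]$. A rational point $x\in[0,1]^n$ with $f(x)\le f^*+\epsilon$ can be computed deterministically, in time polynomial in the size of $f$ and $\log(1/\epsilon)$.
\end{theorem}

\begin{proof}
We may assume that $\epsilon$ is a power of $\frac12$. Let $\Lambda\ge1$ be a rational Lipschitz constant of $f$ on the cube for the maximum norm, of polynomial size. Put $\tau:=\epsilon/(8\Lambda)$ and $X:=[\tau,1-\tau]^n$, so that $\min_X\gap\le\epsilon/8$. By Observation~\ref{split}, $X$ is a short product with $O(\log(1/\tau))$ intervals in each coordinate. Form the cells with $R:=6n^2$. Then $N=O(n^3\log(1/\tau))$.

We maintain a described sublattice $\D$ and a number $M$ such that $\D$ contains every minimizer of $\varphi$, and $\gap(a)\le M$ for all $a\in\D$. Initially $\D=\G$ and $M=\Lambda$. Given $M$, set
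\[
\lambda:=\frac M{8n^3},\qquad\eta:=\frac\lambda{4N^2}.
\]

\emph{Evaluating a cell.} Let $a\in\D$, and let $x^\circ$ minimize $f_\lambda$ over $C(a)$. Then $\gap(x^\circ)\le M+n\lambda/4\le2M$. Since $4M/R^2\le\lambda$, Proposition~\ref{cells}(ii) shows that the matrix~\eqref{hess} at $x^\circ$ is at least $\lambda I$. Applying Lemma~\ref{ellipsoid} in cell coordinates gives $x(a)\in C(a)$ such that $\tilde\varphi(a):=f_\lambda(x(a))$ satisfies
\[
\varphi_\lambda(a)\le\tilde\varphi(a)\le\varphi_\lambda(a)+\eta .
\]

\emph{Restoring submodularity.} The function $\tilde\varphi$ violates each submodular inequality by at most $2\eta$. Write $|a|:=\sum_ka_k$. For incomparable $a$ and $b$,
\[
|a\vee b|^2+|a\wedge b|^2-|a|^2-|b|^2=2\big(|a|-|a\wedge b|\big)\big(|b|-|a\wedge b|\big)\ge2 .
\]
For comparable $a$ and $b$ the submodular inequality is trivial. Hence $\varphi'(a):=\tilde\varphi(a)-\eta|a|^2$ is submodular on $\D$. It satisfies $|\varphi'-\varphi|\le n\lambda/4+\eta N^2\le n\lambda/2$.

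\emph{Halving $M$.} Suppose that $M>\epsilon/2$. Lemma~\ref{prune} with $e=n\lambda/2$ gives a sublattice $\D'$ on which
\[
\gap(a)\le\frac\epsilon8+2n^3\lambda=\frac\epsilon8+\frac M4\le\frac M2 .
\]
We replace $(\D,M)$ by $(\D',M/2)$.

After $O(\log(1/\tau))$ phases, each taking polynomial time, we have $M\le\epsilon/2$. We then return $x(a)$ for any $a\in\D$. Its gap is at most $M+\eta+n\lambda/4\le2M\le\epsilon$.
\end{proof}

An exact rational answer is impossible in general: the minimizer of $x^3-x$ on $[0,1]$ is $1/\sqrt3$.

\begin{observation}
Let $V^+$ be the set of variables in which $f$ is not affine. As in~\cite{DK}, the other variables can be taken binary, so we may give each of them the list of intervals $\{0\},\{1\}$. Proposition~\ref{cells}(ii) and Lemma~\ref{ellipsoid} then involve only the variables in $V^+$. Hence Theorem~\ref{th:cubic} holds for submodular polynomials of any degree, provided that every monomial has degree at most three in the variables of $V^+$.
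\end{observation}

\section{A strongly polynomial algorithm for quadratic objectives}\label{sec:strong}

In this section $f$ is a submodular quadratic with Hessian $2Q$. Our goal is the following result.

\begin{theorem}\label{th:strong}
A global minimizer of Problem~\eqref{QP} can be computed in strongly polynomial time.
\end{theorem}

The algorithm of Section~\ref{sec:cubic} depends on the size of the data through the number of phases and through the number of intervals. We remove the first dependence in Section~\ref{sec:restricted}, and the second in Sections~\ref{sec:round} and~\ref{sec:alg}.

\subsection{Optimizing over a given short product}\label{sec:restricted}

The next algorithm approximates the best gap in a short product within a constant factor, without knowing $f^*$.

\begin{proposition}\label{restricted}
Given a short product $X$, one can compute in strongly polynomial time a point $x\in X$ with $\gap(x)\le3\min_X\gap$.
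\end{proposition}

\begin{proof}
Let $N_0$ be the total number of intervals in $X$, and let $\gamma:=\min_X\gap$. Form the cells with $R:=48n^3N_0$, so that $N\le RN_0$. The Hessian is constant, so Proposition~\ref{cells}(ii), applied at a minimizer in $C(a)$, gives
\begin{equation}\label{curv}
W_aQW_a\succeq-\frac{\gap(a)}{R^2}\,I .
\end{equation}

We use Lemma~\ref{ascent} in cell coordinates in two ways. First, it gives a KKT point $\hat x(a)$ of $f$ on $C(a)$. Let $\hat\varphi(a):=f(\hat x(a))$. Every $x\in C(a)$ has the form $\hat x(a)+W_av$ with $\|v\|_2^2\le n$, and the KKT conditions give $f(x)\ge\hat\varphi(a)+v^\top W_aQW_av$. Thus
\begin{equation}\label{kkt}
0\le\hat\varphi(a)-\varphi(a)\le n\gap(a)/R^2 .
\end{equation}
Second, if $f_\lambda$ is convex on $C(a)$, then a KKT point of $f_\lambda$ gives $\varphi_\lambda(a)$ exactly. Convexity can be tested by Gaussian elimination.

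Start with $\D=\G$ and repeat the following round.
\begin{enumerate}
\item Compute the set $\T$ of Lemma~\ref{test} and the range $\rho$ of $\hat\varphi$ on $\T$. Put $\lambda:=\rho/(4n^3)$.
\item Run the procedure of Lemma~\ref{prune} with $\varphi'=\varphi_\lambda$ and $e=n\lambda/4$. If it queries a cell on which $f_\lambda$ is not convex, stop.
\item If no quadrant was deleted, stop. Otherwise replace $\D$ by $\D'$.
\end{enumerate}
On stopping, return $\hat x(a)$ for any $a\in\D$.

Whenever Step~2 is completed, it has received the true values of the submodular function $\varphi_\lambda$. So $\D$ always contains every minimizer of $\varphi$, and $\min_\D\gap=\gamma$. A quadrant is deleted at most once, so there are at most $N^2+1$ rounds. Only a list of quadrants is passed from one round to the next, so all the numbers have polynomial size.

Let $\Gamma:=\max_\D\gap$ at the start of a round. We claim that the algorithm does not stop in this round if $\Gamma>2\gamma$. In that case, Lemma~\ref{test} and~\eqref{kkt} give
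\[
\frac\Gamma2<\Gamma-\gamma\le3N\Big(\rho+\frac{n\Gamma}{R^2}\Big)\le3N\rho+\frac\Gamma4 .
\]
Hence $\Gamma<12N\rho$ and $\Gamma/R^2<12N_0\rho/R=\lambda$. By~\eqref{hess} and~\eqref{curv}, $f_\lambda$ is convex on every cell of $\D$, so Step~2 is completed. By~\eqref{kkt} we also have $\rho\le2\Gamma$, and Lemma~\ref{prune} gives
\[
\max_{\D'}\gap\le\gamma+n^3\lambda\le\gamma+\Gamma/2<\Gamma .
\]
Thus a quadrant was deleted, which proves the claim.

At termination we therefore have $\Gamma\le2\gamma$. By~\eqref{kkt}, the output has gap at most $(1+n/R^2)\Gamma\le3\gamma$.
\end{proof}

\subsection{Rounding along flat segments}\label{sec:round}

We will build short products from the paths of Lemma~\ref{ascent}. Consider a segment $[p,q]$ in the cube with $u:=q-p\ge0$. We call it \emph{$\Delta$-flat} if all its points have gap at most $\Delta$ and
\begin{equation}\label{flat}
\sum_mu_m\big(|\partial_mf(p)|+|\partial_mf(q)|\big)\le2\Delta .
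\end{equation}
If $\gap(p^0)\le\Delta$, then every segment of the path from $p^0$ is $\Delta$-flat. Indeed, by Lemma~\ref{ascent}(i), $f$ is nonincreasing along the path, and the left side of~\eqref{flat} equals $2(f(p)-f(q))$.

The next lemma shows that we can discard the values very close to the ends of such a segment. Moving one coordinate to an end may be expensive, but it is cheap to move it together with a suitable group of other coordinates.

\begin{lemma}\label{round}
Let $[p,q]$ be $\Delta$-flat, let $0<\sigma\le\frac12$, and let $x\in[0,1]^n$ satisfy $\gap(x)\le\Delta$.
\begin{itemize}
\item[(i)] Suppose that $0<x_k-p_k\le\sigma^{n+1}u_k$. Then there is a set $K\ni k$, with $0<x_m-p_m\le\sigma u_m$ for $m\in K$, such that replacing $x_m$ by $p_m$ for all $m\in K$ increases $f$ by at most $52\sigma\Delta$.
\item[(ii)] Suppose that $0<q_k-x_k\le\sigma^{n+1}u_k$. Then there is a set $K\ni k$, with $0<q_m-x_m\le\sigma u_m$ for $m\in K$, such that replacing $x_m$ by $q_m$ for all $m\in K$ increases $f$ by at most $52\sigma\Delta$.
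\end{itemize}
\end{lemma}

\begin{proof}
The substitution $x\mapsto\one-x$ preserves submodularity and flatness, so it suffices to prove~(i). Consider the ratios $(x_m-p_m)/u_m$ with $u_m>0$, and the $n$ disjoint open intervals $(\sigma^{j+1},\sigma^j)$, $j\in[n]$. The ratio for $m=k$ lies in none of them. Hence one of them, say $(\alpha,\beta)$, contains no ratio. Note that $\alpha=\sigma\beta$. Define
\[
K:=\{m:0<x_m-p_m\le\alpha u_m\},\qquad L:=\{m:x_m>p_m\}\setminus K .
\]
Then $k\in K$, and $x_m-p_m\ge\beta u_m$ for $m\in L$.

Let $v$ agree with $x-p$ on $K$, let $d$ agree with $x-p$ on $L$, and let $\bar u$ agree with $u$ outside $L$. All other entries of these three vectors are zero. Then $0\le v\le\alpha\bar u$, and
\[
x\wedge(p+d)=x-v,\qquad x\vee(p+d)=p+d+v .
\]
By submodularity,
\begin{equation}\label{cost}
f(x-v)-f(x)\le f(p+d)-f(p+d+v)=\big[f(p)-f(p+v)\big]-2d^\top Qv .
\end{equation}
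By~\eqref{identity} with $\tau\in[0,\alpha]^n$, and by~\eqref{flat}, the bracket is at most $2\alpha\Delta$.

To bound the last term, consider the polynomial $\chi(t):=\gap(p+d+t\bar u)$, which has degree at most two. For $t\in[\alpha,\beta]$ we have $p+d+t\bar u=x\vee(p+tu)$, so $0\le\chi(t)\le2\Delta$ by~\eqref{subadd}. Since $\alpha\le\beta/2$, interpolation gives
\[
\chi'(0)=\frac{-14\chi(\beta/2)+24\chi(3\beta/4)-10\chi(\beta)}\beta\ge-\frac{48\Delta}\beta .
\]
On the other hand, $\chi'(0)=\nabla f(p)^\top\bar u+2d^\top Q\bar u$, and $\nabla f(p)^\top\bar u\le2\Delta$ by~\eqref{flat}. The entries of $Qd$ outside $L$ are nonpositive. Therefore
\[
-2d^\top Qv\le-2\alpha\,d^\top Q\bar u\le2\alpha\Delta+48\sigma\Delta .
\]
Substituting in~\eqref{cost} and using $\alpha\le\sigma$ proves the lemma.
\end{proof}

\subsection{The algorithm}\label{sec:alg}

The main step finds a coordinate that equals $1$ in a minimizer. Its hypothesis cannot be checked, but the procedure runs in strongly polynomial time whether or not the hypothesis holds. In the statement, $n$ may be any upper bound on the dimension; the proof of Lemma~\ref{round} is unaffected by this. An empty join is understood to be $0$.

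\begin{proposition}\label{step}
Suppose that $0$ is a supersolution, and let points $y^1,\dots,y^r$ of the cube be given, with $r\le n$. One can compute in strongly polynomial time a point $w$ of the cube with the following property. If
\begin{itemize}
\item[(H1)] $M:=\gap(0)>0$ and $\gap(y^j)\le2M$ for all $j$, and
\item[(H2)] $x^*=\up\big(\bigvee_{j\in J}y^j\big)$ is a minimizer for some $J\subseteq[r]$,
\end{itemize}
then $\emptyset\ne A(w)\subseteq A(x^*)$.
\end{proposition}

\begin{proof}
Put $\sigma:=1/(2000n^3)$ and $\eta:=\sigma^{n+1}$.

\emph{The short product.} For each coordinate $k$ and each $\theta\in\{0,y^1_k,\dots,y^r_k\}$, compute the path of Lemma~\ref{ascent} from
\[
y(k,\theta):=\bigvee\{y^j:\ y^j_k\le\theta\}.
\]
Let $P$ be the set of all vertices of these paths. For each coordinate $m$ define
\[
X_m:=\{p_m:p\in P\}\cup\bigcup_{[p,q]}\,[p_m+\eta u_m,\ q_m-\eta u_m],
\]
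where $[p,q]$ runs over the $O(n^3)$ segments of the paths and $u=q-p$. We have $p_m+\eta u_m\ge\eta q_m$ and $1-q_m+\eta u_m\ge\eta(1-p_m)$. So, by Observation~\ref{split}, each interval of positive length in this union can be cut into $O(n\log(2n))$ short intervals. Cutting at all the endpoints and sorting, we present $X:=\prod_mX_m$ as a short product whose number of intervals is polynomial in $n$.

\emph{The procedure.} For each $k$ and $s$, let $z^{k,s}$ be the output of Proposition~\ref{restricted} for the product obtained from $X$ by keeping only the first $s$ intervals of $X_k$. Let $\mu$ be the least of the values $f(z^{k,s})$. Call $(k,s)$ \emph{accepted} if
\[
f(z^{k,s})\le\mu+\frac{f(0)-\mu}{4n}.
\]
If some $k$ has no accepted pair, return $w=0$. Otherwise, let $s(k)$ be the least $s$ such that $(k,s)$ is accepted, put $z:=\bigwedge_kz^{k,s(k)}$, and return $w:=\up(z/2)$. The whole computation is strongly polynomial.

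From now on assume (H1) and (H2). By~\eqref{subadd}, every $y(k,\theta)$ has gap at most $\Delta:=2nM$, so all the segments are $\Delta$-flat.

\emph{A good point in $X$.} We claim that there is $x'\in X$ with
\begin{equation}\label{good}
\gap(x')\le\frac M{16n},\qquad x'\le\frac43\,x^* .
\end{equation}
Fix $k$, and let $\theta$ be the $k$th coordinate of $\bigvee_{j\in J}y^j$. The point $y(k,\theta)$ lies above this join and has $k$th coordinate $\theta$. The map $\up$ is monotone, so
\[
y(k,\theta)_k\le x^*_k\le\up(y(k,\theta))_k .
\]
Hence the $k$th coordinate takes the value $x^*_k$ somewhere on the path from $y(k,\theta)$. Consequently, if $x^*_k\notin X_k$, then some segment satisfies $0<x^*_k-p_k<\eta u_k$ or $0<q_k-x^*_k<\eta u_k$.

Start from $x=x^*$. While $x_k\notin X_k$ for some $k$, apply Lemma~\ref{round} to such a segment. Every coordinate $m$ that changes receives a value in $X_m$. Thus a coordinate with $x_k\notin X_k$ still has its original value $x^*_k$, and there are at most $n$ steps. Throughout, the gap is at most
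\[
52n\sigma\Delta\le\frac M{16n}\le\Delta,
\]
so the lemma remains applicable. A coordinate increases only in case~(ii), where $x_m\ge q_m-\sigma u_m\ge(1-\sigma)q_m$. The final point therefore satisfies $x'\le(1-\sigma)^{-n}x^*\le\frac43x^*$. This proves~\eqref{good}.

\emph{The output.} Fix $k$, and let $s$ be the index of an interval of $X_k$ that contains $x'_k$. By Proposition~\ref{restricted} and~\eqref{good}, $\gap(z^{k,s})\le3M/(16n)$. It follows that $0\le\mu-f^*\le3M/(16n)$, and hence $3M/4\le f(0)-\mu\le M$. So $(k,s)$ is accepted, and $s(k)\le s$.

The $s$th interval is short, so its right end is at most $\frac32x'_k\le2x^*_k$. Therefore $z_k\le2x^*_k$. This holds for every $k$, so $z/2\le x^*$. Since $x^*$ is a supersolution, $w\le x^*$ and $A(w)\subseteq A(x^*)$.

Every accepted pair has $\gap(z^{k,s})\le7M/(16n)$. By~\eqref{subadd}, $\gap(z)<M$, that is, $f(z)<f(0)$. Moreover $0\le z\le2w$. If $A(w)$ were empty, this would contradict Lemma~\ref{barrier} with $y=0$.
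\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:strong}]
For $j\in\{0,1,\dots,n\}$ we maintain a set $B_j\subseteq[n]$ and the point $y^j:=\up(\one_{B_j})$, where $\one_B$ is the incidence vector of $B$. Initially $B_0=\emptyset$, $B_j=\{j\}$ for $j\ge1$, and all indices are \emph{active}. While an active index exists, we perform the following round.
\begin{enumerate}
\item Choose an active $j$ for which $f(y^j)$ is largest, and record $y^j$. If $y^j=\one$, deactivate $j$ and end the round.
\item Drop the variables in $A(y^j)$, and map the box $\{x:y^j\le x\le\one\}$ onto a unit cube by an increasing affine change of each remaining variable. Apply Proposition~\ref{step} to the images of the points $y^j\vee y^i$, for all active $i\ne j$. Let $w$ be its output, in the original coordinates.
\item If $A(w)\ne A(y^j)$, set $B_j:=A(w)$. Otherwise deactivate $j$.
\end{enumerate}
At the end we return the best recorded point.

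The change of variables in Step~2 preserves submodularity. It also identifies the supersolutions of the new problem with the supersolutions above $y^j$. In particular, the new origin is a supersolution. Each round enlarges some $B_j$ or deactivates an index, so there are at most $(n+1)^2$ rounds. The points $y^j$ are recomputed from the sets $B_j$ and the input, so sizes do not accumulate. Hence the algorithm is strongly polynomial.

To prove correctness, take any minimizer $x$, and put $A^*:=A(x)$ and $x^*:=\up(\one_{A^*})$. Then $x^*\le x$ and $A(x^*)=A^*$, so $x^*$ is a minimizer by Lemma~\ref{barrier}. Let $J:=A^*\cup\{0\}$. Suppose that no minimizer is ever recorded. We show by induction that every $j\in J$ stays active and satisfies $B_j\subseteq A^*$.

This holds initially, and a round with $j\notin J$ does not affect it. Consider a round with $j\in J$. By the induction hypothesis, and since $i\in B_i$ for $i\ge1$,
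\[
\one_{A^*}\le\bigvee_{i\in J}y^i\le x^*,\qquad\text{so that}\qquad x^*=\up\Big(\bigvee_{i\in J}y^i\Big).
\]
Thus the box in Step~2 contains $x^*$, its optimal value is $f^*$, and (H2) holds. The recorded point $y^j$ is not a minimizer, so $M:=\gap(y^j)>0$. By the choice of $j$ and~\eqref{subadd}, $\gap(y^j\vee y^i)\le2M$ for all active $i$. This is (H1). Proposition~\ref{step} now gives $A(y^j)\subsetneq A(w)\subseteq A^*$, which completes the induction.

The index $0$ thus stays active forever, a contradiction. So a minimizer is recorded.
\end{proof}

\section{Extensions and open questions}\label{sec:ext}

Theorems~\ref{th:cubic} and~\ref{th:strong} extend by an affine change of variables to arbitrary bounded boxes, and to objectives that become submodular when a given set of variables is reflected.

Separable terms can be considerably more general. Let $0=\theta_0\le\theta_1\le\dots\le\theta_m=1$, and let $g_1,\dots,g_m$ be univariate polynomials of degree at most two. We call
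\[
h(t):=\min\{g_s(t):\ s\in[m],\ \theta_{s-1}\le t\le\theta_s\}
\]
\emph{piecewise quadratic}. Pieces may be single points, so this class includes fixed charges and $\ell_0$ penalties, as well as truncated quadratic losses. For quadratic objectives on bounded boxes, the next result removes the convexity assumption of~\cite{GH}.

\begin{corollary}
Let $f$ be a submodular quadratic and let $h_1,\dots,h_n$ be piecewise quadratic, all with rational data. Then $f(x)+\sum_ih_i(x_i)$ can be minimized over $[0,1]^n$ in strongly polynomial time.
\end{corollary}

\begin{proof}
Move the square terms of $f$ into the functions $h_i$. For each $i$, with the index $i$ suppressed, introduce variables $\xi_s\in[\theta_{s-1},\theta_s]$ for $s\in[m]$ and $b_s\in[0,1]$ for $s\in[m-1]$. Substitute $x_i=\sum_s(\xi_s-\theta_{s-1})$ in $f$, and replace $h_i$ by
\[
g_1(0)+\sum_{s\le m}\big(g_s(\xi_s)-g_s(\theta_{s-1})\big)+\sum_{s<m}b_s\big(g_{s+1}(\theta_s)-g_s(\theta_s)\big).
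\]
Compute from the data a number $\kappa$ that exceeds the range of the resulting function on its box, and the absolute values of all its partial derivatives there. For each $i$, add the nonnegative penalty
\[
\kappa\sum_{s<m}\big[b_s(\theta_s-\xi_s)+(1-b_s)(\xi_{s+1}-\theta_s)\big]+\kappa\sum_{s<m-1}b_{s+1}(1-b_s).
\]
All bilinear coefficients are nonpositive, so Theorem~\ref{th:strong} yields a minimizer. The objective is affine in each $b_s$, so we can make these variables binary one at a time without losing optimality.

By the choice of $\kappa$, each sequence $b$ is then nonincreasing, say $b_s=1$ exactly for $s<r$. Again by the choice of $\kappa$, we have $\xi_s=\theta_s$ for $s<r$ and $\xi_s=\theta_{s-1}$ for $s>r$. At every point of this form the penalty vanishes, $x_i=\xi_r$, and the expression that replaced $h_i$ equals $g_r(x_i)$. All choices of $r$ and $x_i\in[\theta_{r-1},\theta_r]$ arise in this way, so $x$ solves the original problem.
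\end{proof}

For binary variables, a fixed number of bilinear terms with the wrong sign can be handled by enumeration. For continuous variables this fails already with one such term.

\begin{theorem}\label{th:hard}
Minimizing a quadratic function over $[0,1]^n$ is $\NP$-hard even if exactly one bilinear term has a positive coefficient and only two variables appear squared.
\end{theorem}

\begin{proof}
We reduce from the maximum cut problem~\cite{GJS} on a graph $([m],E)$ with $E\ne\emptyset$. Rescaling a box to the unit cube preserves the signs of the quadratic coefficients. So we may use variables $s,r\in[-1,1]^m$ and $t,t'\in[-3,3]$. Put $w_k:=4^{-k}$, $B:=\sum_kw_ks_k$ and $B':=\sum_kw_kr_k$, and define
\[
\Phi:=\frac{4t^2+6tt'+4t'^2}7-2tB-2t'B'-14\sum_{j\ne k}w_jw_ks_jr_k+14\sum_kw_k^2 ,
\]
where $(j,k)$ runs over ordered pairs. The objective is
\[
\Phi-\delta\sum_{\{j,k\}\in E,\ j<k}s_jr_k,\qquad\delta:=\frac{16^{-m}}{2|E|}.
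\]
Its only bilinear term with a positive coefficient is $tt'$. It is affine in each $s_k$ and each $r_k$, so we may assume that $s,r\in\{-1,1\}^m$. Put $e:=(s+r)/2\in\{-1,0,1\}^m$.

The minimum over $(t,t')$ is attained at $(4B-3B',\,4B'-3B)$, which is feasible because $|B|,|B'|\le\frac13$. Substituting it gives
\[
\min_{t,t'}\Phi=-4(B+B')^2+14\sum_kw_k^2(1+s_kr_k)=-16\Big(\sum_kw_ke_k\Big)^2+28\sum_kw_k^2e_k^2 .
\]
Since $\sum_{j>k}w_j\le w_k/3$, we have $(\sum_kw_ke_k)^2\le\frac53\sum_kw_k^2e_k^2$. The displayed value is therefore $0$ if $e=0$, and at least $\frac4316^{-m}$ otherwise. The edge terms have total absolute value at most $\frac1216^{-m}$. So $r=-s$ at the optimum, and the optimal value is $\delta(|E|-2c^*)$, where $c^*$ is the size of a maximum cut.
\end{proof}

We close with three questions. First, our running times are polynomials of high degree, and we have not tried to optimize them. Can general submodular function minimization be replaced by minimum cut computations? Second, what is the complexity of comparing the minimum of a submodular cubic exactly with a rational number? This contains the sum of square roots problem, because the minimum of $(x^3-3ax)/(2a)$ over $[0,a]$ is $-\sqrt a$ for $a\ge1$. Third, both of our algorithms choose their convex subproblems after seeing the objective. It would be interesting to know whether a single semidefinite formulation of polynomial size can be exact for all instances of Problem~\eqref{QP} in a given dimension.

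\end{document}
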